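# Formality of sheaves on flag varieties: good primes are necessary and sufficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bruhat-constructible derived category of a finite or affine flag variety is formal if and only if the characteristic of the coefficient field is good. This disproves the expectation of Achar and Riche that formality holds in all characteristics. We prove formality integrally and for all partial flag varieties. We also determine when the Borel- and Iwahori-equivariant categories of an almost simple group are formal, apart from two cases in rank two. Finally, the p-Kazhdan–Lusztig character formula for tilting perverse sheaves fails for SO₇ in characteristic 2, and for some Kac–Moody group in every positive characteristic.

## 1. Introduction

### 1.1. The problem

Let $G\supset B\supset T$ be a connected complex reductive group, a Borel subgroup and a maximal torus. Let $X$ be either $G/B$ (the *finite case*) or the neutral component of the affine flag variety of $G$ (the *affine case*). Let $(W,\Sigma)$ be the corresponding Coxeter system. For $I\subset\Sigma$ with $W_I$ finite, let $\pi_I:X\to X^I$ be the projection to the partial flag variety.

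Let $k$ be a commutative noetherian ring of finite global dimension. Write $D(X^I,k)$ for the bounded Bruhat-constructible derived category, with supports in finitely many cells. Write $D_T(X^I,k)$ for its $T$-equivariant version. This is the Borel-equivariant derived category in the finite case, and the Iwahori-equivariant one (without loop rotation) in the affine case.

Let $\delta$ be the skyscraper sheaf at the base point, and put $\Theta_s=\pi_s^!\pi_{s*}$. Both categories are generated by the *Bott–Samelson complexes* $\pi_{I*}\Theta_{s_n}\cdots\Theta_{s_1}\delta$. We call the category **formal** if the dg category of these complexes is quasi-isomorphic to its cohomology.

Over a field or a complete discrete valuation ring, one may equivalently use the indecomposable parity sheaves $\mathcal E_w$ of [JMW]. In the finite case, formality then means that $R\mathrm{End}(\bigoplus\mathcal E_w)$ is a formal dg algebra. It identifies the category with the perfect derived category
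$$\mathrm{per}(\mathbf E),\qquad \mathbf E=\big(\mathrm{Ext}^\bullet(\textstyle\bigoplus\mathcal E_w,\bigoplus\mathcal E_w),\ d=0\big).$$

For $k$ a field, a related question is whether the indecomposable tilting perverse sheaves $\mathcal T_w$ on $X$ satisfy
$$(\mathcal T_w:\Delta_x)=\check h_{x,w}.\tag{1}$$
Here $\check h_{x,w}$ is the total dimension of the stalk at $x$ of the parity sheaf $\check{\mathcal E}_w$ on the Langlands dual flag variety $\check X$. It is the value at $1$ of a $p$-Kazhdan–Lusztig polynomial.

### 1.2. Previous results

- Schnürer [Sch] proved equivariant formality for $G/P$ in characteristic $0$. Weidner [We] proved it in characteristic $p$ when the integral IC sheaves are parity and $p$ exceeds a bound, which is at least $\operatorname{rk}T+1$.
- Riche, Soergel and Williamson [RSW] proved non-equivariant formality for $G/B$ when $p>2\dim G/B+1$. Achar and Riche [AR1, AR2] proved it, and (1), for all good $p$. After their formality theorem they write: "We expect this to hold even when $\ell$ is bad for $G$" [AR2, §1.4]. The relation between mixed and ordinary sheaves in bad characteristic is also left open in [BR1, §1.7].
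- In the affine case, Riche [Ri] proved (1) and constructed a non-equivariant degrading functor. His proof rests on [BR2], whose hypotheses include $p>n$ in type $B_n$, $p>19$ in type $E_7$ and $p>31$ in type $E_8$.
- The analogue of (1) in the *mixed* category, the homotopy category of parity sheaves, holds for all Kac–Moody groups and all $p$ [AMRW2].

### 1.3. New results

Let $z$ and $f$ be the orders of the centre and of the fundamental group of $G/Z(G)^\circ$.

**Theorem A.** *Suppose that the bad primes of $G$ are invertible in $k$. Then $D(X^I,k)$ is formal for every $I$, in both the finite and the affine case. If moreover $z$ or $f$ is invertible in $k$, then $D_T(X^I,k)$ is formal.*

In particular, for $GL_n$, $SL_n$ and $PGL_n$ all these categories are formal over $\mathbb Z$. Theorem A also implies (1) for affine flag varieties in every good characteristic (Lemma 7.1).

**Theorem B.** *Let $G$ be almost simple and $k$ a field of characteristic $p>0$. In both the finite and the affine case:*

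1. *$D(X,k)$ is formal if and only if $p$ is good. If $p$ is bad, there is no $k$-linear triangulated equivalence at all between $D(G/B,k)$ and $\mathrm{per}(\mathbf E)$.*
2. *Exclude type $B_2$ with $p=2$ and type $G_2$ with $p=3$. Then $D_T(X,k)$ is formal if and only if $p$ is good and $p\nmid\gcd(z,f)$.*

We do not decide equivariant formality in the two excluded cases. The last condition is a real one. For $p=2$, the groups $SL_4$ and $SO_6$ have isomorphic equivariant Ext-algebras, but only the first has a formal equivariant category.

**Theorem C.** *Let $k$ be a field of characteristic $p>0$, and let $n>p$. Consider the Kac–Moody group with simple roots $\alpha_0,\dots,\alpha_{n-1}$, where $\alpha_1,\dots,\alpha_{n-1}$ form a chain $I$ of type $A_{n-1}$ and $\alpha_0$ is joined only to $\alpha_1$, with*
$$\langle\alpha_1,\alpha_0^\vee\rangle=-p,\qquad \langle\alpha_0,\alpha_1^\vee\rangle=-1.$$
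*Let $w$ be the longest element of $W_Is_0W_I$. Then*
$$(\mathcal T_w:\Delta_e)\le p<n=\check h_{e,w}.$$
*In particular, (1) fails for $SO_{2n+1}$ in characteristic $2$ for all $n\ge3$.*

### 1.4. Method

Tilting sheaves are governed by the $K$-theory of $\check X$ [BR1, Ta, EE], whereas mixed tilting sheaves are governed by its cohomology. In good characteristic, a $W$-equivariant substitute for the logarithm grades the category of tilting sheaves (§3). The equivariant category is described by a Koszul complex over it (§4). Localization to fixed points then shows that the resulting grading is pure (§5). No Frobenius is used, so there are no eigenvalues to separate modulo $p$. In bad characteristic we show that $K$-theory and cohomology differ (§§6–8).

## 2. Tilting sheaves

In this section $k$ is a field or a subring of $\mathbb Q$, and $X$ may be any Kac–Moody flag variety.

### 2.1. Bases of morphisms

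For a cell $c$ of $X^I$, let $\Delta_c$ and $\nabla_c$ be the standard and costandard perverse sheaves. The complex $R\mathrm{Hom}(\Delta_c,\nabla_{c'})$ is $k$ if $c=c'$ and $0$ otherwise.

A complex is *tilting* if its stalks and costalks on each cell $c$ are free and lie in degree $-\dim c$. Equivalently, it has both a standard and a costandard flag. So $R\mathrm{Hom}$ between tilting sheaves is free and lies in degree $0$.

For each $c$, let $\mathcal U_c$ be any tilting sheaf supported on $\bar c$ and of rank one on $c$. There are canonical maps $\Delta_c\to\mathcal U_c\to\nabla_c$. Every map from a tilting sheaf to $\nabla_c$ lifts to $\mathcal U_c$, and dually. The following is a version of the cellular basis of [AST].

**Lemma 2.1.** *Let $\mathcal T,\mathcal T'$ be tilting. Let $f^c_i:\mathcal T\to\mathcal U_c$ lift a basis of $\mathrm{Hom}(\mathcal T,\nabla_c)$, and let $g^c_j:\mathcal U_c\to\mathcal T'$ extend a basis of $\mathrm{Hom}(\Delta_c,\mathcal T')$. Then the $g^c_jf^c_i$ form a basis of $\mathrm{Hom}(\mathcal T,\mathcal T')$.*

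*Proof.* Let $U$ be an open union of cells in which $c$ is closed. Restriction of morphisms from $U$ to $U\setminus c$ is onto, with kernel $\mathrm{Hom}(i_c^*\mathcal T,i_c^!\mathcal T')$. The maps $g^c_jf^c_i|_U$ form a basis of this kernel. Now induct on $U$. ∎

### 2.2. The Soergel description

Choose a root datum for $X$, with cocharacter lattice $\tilde\Lambda$, such that the simple coroots are linearly independent and each simple root $\tilde\Lambda\to\mathbb Z$ is onto. Put $R=\mathbb Z[\tilde\Lambda]$. For a word $\underline w=(s_1,\dots,s_n)$ in $\Sigma$, put
$$\mathsf B_{\underline w}=R\otimes_{R^{s_1}}\cdots\otimes_{R^{s_n}}R,\qquad A(\underline x,\underline y)=\mathrm{Hom}_{R\text{-}R}(\mathsf B_{\underline x},\mathsf B_{\underline y}).$$
Let $q:\tilde X\to X$ be the enhanced flag variety, a torsor under the maximal torus.

We use the following result of Eberhardt and Eteve [EE, §6, especially Theorem 6.26 and Corollary 6.27]. In finite type it is due to Taylor [Ta].

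> The monoidal category of universal monodromic sheaves on $\tilde X$ has standard and costandard objects $\hat\Delta_w,\hat\nabla_w$, formed from the universal local systems on the strata. It has tilting objects $\hat{\mathcal T}_{\underline w}=\hat{\mathcal T}_{s_1}*\cdots*\hat{\mathcal T}_{s_n}$. There is an exact monoidal functor $\mathbb V$ to the derived category of $R$-bimodules, compatible with left and right monodromy. It sends $\hat\Delta_w$ and $\hat\nabla_w$ to the twisted bimodule $R_w$, and $\hat{\mathcal T}_{\underline w}$ to $\mathsf B_{\underline w}$. It induces isomorphisms $\mathrm{Hom}(\hat{\mathcal T}_{\underline x},\hat{\mathcal T}_{\underline y})\cong A(\underline x,\underline y)$.

Shift $q_!$ so that it sends $\hat\Delta_w,\hat\nabla_w$ to $\Delta_w,\nabla_w$. Then $\mathcal T_{\underline w}=k\otimes q_!\hat{\mathcal T}_{\underline w}$ is tilting, and $\mathcal T_\varnothing=\delta$. If $\underline w$ is a reduced word for $w$, we may take $\mathcal U_w=\mathcal T_{\underline w}$.

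The tilting sheaf $\mathcal T_s$ on $\mathbb P^1$ has no cohomology, and $\pi_{s*}$ commutes with left convolution. Hence
$$\pi_{s*}\mathcal T_{\underline ws}=0.\tag{2}$$

Let $\mathcal A$ be the $k$-linear category with objects $\mathcal T_{\underline w}$. We regard $k$ as an $R$-algebra through the augmentation.

**Proposition 2.2.**

1. *$A(\underline x,\underline y)$ is a finite free right $R$-module, and $\mathcal A=A\otimes_Rk$. The left $R$-action is the monodromy of the torus action on $X$.*
2. *For every field $\kappa$, the map $A(\underline x,\underline y)\otimes_R\kappa\to\mathrm{Hom}_\kappa(\mathsf B_{\underline x}\otimes_R\kappa,\mathsf B_{\underline y}\otimes_R\kappa)$ is injective.*

*Proof.* (1) The complex $R\mathrm{Hom}(\hat\Delta_x,\hat\nabla_y)$ is $R$ if $x=y$ and $0$ otherwise, which gives freeness. On monodromic sheaves, $q^!q_!$ is fibrewise homology, that is, $-\otimes^L_R\mathbb Z$. The description of $\mathcal A$ follows by adjunction.

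(2) We follow [BBM]. The category $D(X,\kappa)$ is the bounded homotopy category of finite sums of the $\mathcal T_{\underline w}$. So $\mathcal T_{\underline w}\mapsto \mathsf B_{\underline w}\otimes_R\kappa$ extends to a triangulated functor $D(X,\kappa)\to D^b(\kappa)$. Writing $\hat\Delta_w$ and $\hat\nabla_w$ as complexes of tilting objects, we see that it sends $\Delta_w$ and $\nabla_w$ to $R_w\otimes_R\kappa=\kappa$. It is therefore t-exact and does not kill $\delta$.

If $vs<v$, then $IC_v=\pi_s^*\mathcal F[1]$ with $\mathcal F$ perverse. Since $\pi_{s*}\Delta_w\in{}^pD^{\ge0}$, we get $\mathrm{Hom}(IC_v,\Delta_w)=0$. So every nonzero subobject of a tilting sheaf contains $\delta$. Apply this to the image of a nonzero morphism. ∎

### 2.3. Partial flag varieties

Let $J_I\subset\mathcal A$ be the ideal spanned by the maps that factor through some $\mathcal T_{\underline ws}$ with $s\in I$. Put $\mathcal A^I=\mathcal A/J_I$.

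**Lemma 2.3.** *The objects $\pi_{I*}\mathcal T_{\underline w}$ are tilting and generate $D(X^I,k)$. The functor $\pi_{I*}$ identifies $\mathcal A^I$ with the full subcategory on these objects.*

*Proof.* Write $\pi=\pi_I$. For $x$ minimal in $xW_I$ and $u\in W_I$, we have
$$\pi_*\Delta_{xu}=\Delta^I_x[-\ell(u)],\qquad \pi_*\nabla_{xu}=\nabla^I_x[\ell(u)].\tag{3}$$
Let $\mathcal T$ be tilting. Over every residue field of $k$, (3) shows that $\pi_*\mathcal T$ is perverse, with stalks on each cell $c$ in degrees $\ge-\dim c$ and costalks in degrees $\le-\dim c$. So $\pi_*\mathcal T$ is tilting. For $\underline x$ a reduced word of a minimal $x$, the sheaf $\pi_*\mathcal T_{\underline x}$ can serve as $\mathcal U_{xW_I}$. This proves generation.

Let $x$ be minimal. There is a triangle $\mathcal N\to\nabla_x\to\pi^!\nabla^I_x$. Here $\mathcal N$ is an iterated extension of the $\nabla_{xu}[\ell(u)-1]$ with $u\ne e$, beginning with $\bigoplus_{s\in I}\nabla_{xs}$. Applying $\mathrm{Hom}(\mathcal T,-)$ gives an exact sequence
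$$\bigoplus_{s\in I}\mathrm{Hom}(\mathcal T,\nabla_{xs})\to\mathrm{Hom}(\mathcal T,\nabla_x)\to\mathrm{Hom}(\pi_*\mathcal T,\nabla_x^I)\to0.$$
A composite $\mathcal T\to\nabla_{xs}\to\nabla_x$ lifts to $\mathcal T\to\mathcal T_{\underline xs}\to\mathcal T_{\underline x}$. The last term of the sequence is free. So in Lemma 2.1 we can choose some of the $f_i^x$ in $J_I$, and the others so that their images under $\pi_*$ lift a basis of $\mathrm{Hom}(\pi_*\mathcal T,\nabla_x^I)$. Choose the $g_j^x$ dually. For $x$ not minimal, use a reduced word ending in $I$.

Now every basis element $g_j^xf_i^x$ either lies in $J_I$ or belongs to a family that $\pi_*$ maps to a basis of $\mathrm{Hom}(\pi_*\mathcal T,\pi_*\mathcal T')$, by Lemma 2.1 on $X^I$. Finally, $\pi_*J_I=0$ by (2). ∎

## 3. A grading on tilting sheaves

In §§3–5, $X$ is as in §1.1, and $k$ is a subring of $\mathbb Q$ in which the bad primes are invertible.

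Let $\Lambda$ be the direct sum, over the simple factors of $G$, of the following lattices: $\mathbb Z^n$ for a factor of type $A_{n-1}$, and the coweight lattice for any other factor. In the finite case take $\tilde\Lambda=\Lambda$. In the affine case add a summand $\mathbb ZK$ for each factor, with $\alpha_0=-\theta$ and $\alpha_0^\vee=K-\theta^\vee$, where $\theta$ is the highest root. These data satisfy the conditions of §2.2. The projection $\tilde\Lambda\to\Lambda$ is $W$-equivariant, with $W$ acting on $\Lambda$ through the finite Weyl group.

Let $\hat R$ be the completion of $k[\Lambda]$ at the augmentation ideal $\mathfrak i$. Put $V=\Lambda\otimes k=\mathfrak i/\mathfrak i^2$. Let $S=\mathrm{Sym}(V)$, with $V$ in *weight* $1$.

**Lemma 3.1** (compare [AR1, Proposition 5.5]). *The map $\mathfrak i\to V$ has a $W$-equivariant section $\sigma$. It identifies $\hat R$ equivariantly with the completion of $S$.*

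*Proof.* We treat each factor separately. For $\mathbb Z^n$, put $\sigma(\epsilon_i)=e^{\epsilon_i}-1$. In the other types, choose an invariant form and a Weyl orbit $O\subset\Lambda$. By irreducibility, $\sum_{\mu\in O}(v,\mu)\mu=cv$, where $c=|O|(\mu,\mu)/\mathrm{rank}$. Put
$$\sigma(v)=c^{-1}\sum_{\mu\in O}(v,\mu)(e^\mu-1).$$
In types $B,C,D$, take the standard form and $O=\{\pm\epsilon_i\}$. Then $c=2$ and $(\Lambda,\mu)\subset\frac12\mathbb Z$. In types $G_2,F_4,E_6,E_7,E_8$, take the short coroots, with $(\mu,\mu)=2$. Then $(\Lambda,\mu)\subset\mathbb Z$ and $c=6,12,24,36,60$ respectively. Only bad primes occur in denominators. ∎

From now on we regard $S$ as a subring of $\hat R$.

**Proposition 3.2.** *The monodromy action of $k[\Lambda]$ on $\mathcal A$ extends to a central action of $\hat R$. There is a $\mathbb Z$-grading on the morphisms of $\mathcal A$, compatible with composition, in which $V\subset\hat R$ acts with weight $1$.*

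*Proof.* We describe morphisms by their generic decomposition, as in [Abe]. For $\underline x=(s_1,\dots,s_n)$ and $\mathbf e\in\{0,1\}^n$, put $u_i(\mathbf e)=s_n^{e_n}\cdots s_{i+1}^{e_{i+1}}\in W$ for $0\le i\le n$. Consider the right $R$-linear map
$$\mathsf B_{\underline x}\to R^{2^n},\qquad f_0\otimes\cdots\otimes f_n\mapsto\Big(\prod_i u_i(\mathbf e)f_i\Big)_{\mathbf e}.\tag{4}$$
Let $R'$ be $R$ with $1-e^{\beta^\vee}$ inverted for all real coroots $\beta^\vee$. Then (4) becomes an isomorphism over $R'$. For $n=1$ this is seen in the basis $1\otimes1,\ e^\varpi\otimes1$, where $\langle\alpha_s,\varpi\rangle=1$. The general case follows by induction.

On the coordinate $\mathbf e$, the left action of $r\in R$ is multiplication by $u_0(\mathbf e)r$. Call a matrix indexed by pairs $(\mathbf e,\mathbf e')$ a *block matrix* if its entries vanish unless $u_0(\mathbf e)=u_0(\mathbf e')$ in $W$. Since $W$ acts faithfully on $\tilde\Lambda$, the module $A(\underline x,\underline y)\otimes_RR'$ consists of all block matrices over $R'$.

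Put $\hat A=A\otimes_R\hat R$, $\hat{\mathsf B}_{\underline x}=\mathsf B_{\underline x}\otimes_R\hat R$ and $Q=\mathrm{Frac}\,\hat R$. Real coroots have nonzero image in $\Lambda$, so $R\to Q$ factors through $R'$. Thus $\hat{\mathsf B}_{\underline x}$ embeds in $\hat R^{2^n}$, and $\hat A\otimes Q$ consists of all block matrices over $Q$.

Every maximal ideal of $\hat R$ contains $\mathfrak i$. By Proposition 2.2(2), the map of finite free modules
$$\hat A(\underline x,\underline y)\to\mathrm{Hom}_{\hat R}(\hat{\mathsf B}_{\underline x},\hat{\mathsf B}_{\underline y})$$
is injective modulo every maximal ideal. So it is split injective. Therefore
$$\hat A(\underline x,\underline y)=\{\varphi\in\mathrm{Hom}_{\hat R}(\hat{\mathsf B}_{\underline x},\hat{\mathsf B}_{\underline y}):\ \varphi\otimes Q\text{ is a block matrix}\}.\tag{5}$$

By (4), $\hat{\mathsf B}_{\underline x}$ is the $\hat R$-subalgebra of $\hat R^{2^n}$ generated by the vectors $(u_i(\mathbf e)r)_{\mathbf e}$ with $r\in k[\Lambda]$. Submodules of $\hat R^{2^n}$ are closed. So we get the same subalgebra if $r$ ranges over $\hat R$, or over its dense subring $S$. Hence $\hat{\mathsf B}_{\underline x}=M_{\underline x}\otimes_S\hat R$, where $M_{\underline x}\subset S^{2^n}$ is the graded $S$-subalgebra generated by these vectors for $r\in V$.

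Let $A^{\rm gr}(\underline x,\underline y)\subset\mathrm{Hom}_S(M_{\underline x},M_{\underline y})$ consist of the maps given generically by block matrices. It is defined by finitely many homogeneous $S$-linear conditions, so it is graded. By flatness and (5), $\hat A=A^{\rm gr}\otimes_S\hat R$. Thus $\mathcal A=A^{\rm gr}\otimes_Sk$ is graded.

Finally, $r\in\hat R$ acts by the diagonal matrix $(u_0(\mathbf e)r)_{\mathbf e}$. This matrix lies in (5), commutes with all block matrices, and has weight $1$ when $r\in V$. ∎

The ideal $J_I$ is generated by identity morphisms, so it is homogeneous. Thus every $\mathcal A^I$ inherits the grading and the $\hat R$-action.

## 4. A graded model of the equivariant category

Let $\lambda_1,\dots,\lambda_r$ be a basis of $\Gamma=X_*(T)$, which acts on $\mathcal A^I$ by monodromy. Form the Koszul dg category
$$\mathcal K^I=\mathcal A^I\otimes^L_{k[\Gamma]}k=\mathcal A^I\otimes\textstyle\bigwedge(\xi_1,\dots,\xi_r),\qquad \deg\xi_i=-1,\quad d\xi_i=e^{\lambda_i}-1.$$
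Write $\mathcal K=\mathcal K^\varnothing$, and write $\mathrm{Mod}$ for the derived $\infty$-category of right dg modules.

**Proposition 4.1.** *There are fully faithful embeddings of $k$-linear stable $\infty$-categories $D_T(X^I,k)\subset\mathrm{Mod}(\mathcal K^I)$. The $\mathcal A^I$-module underlying an object $\mathcal F$ is $R\mathrm{Hom}(-,\mathrm{For}\,\mathcal F)$. The functors $\pi_{I*}$ and $\pi_I^!$ become induction and restriction along $\mathcal K\to\mathcal K^I$.*

*Proof.* We use the description of topological torus actions on categories in [Te].

The Borel construction of $X^I$ is a stratified fibre bundle over $BT$. To an open set $U\subset BT$, attach the $\infty$-category of constructible complexes on its preimage that are locally constant along the strata. This is a sheaf of $\infty$-categories. For $U$ contractible, restriction to a fibre identifies its value with $D(X^I,k)$. So it is a local system on $BT$, with global sections $D_T(X^I,k)$. Consequently $D_T(X^I,k)$ is a full subcategory of $\mathcal C^{hT}$, where $\mathcal C=\mathrm{Ind}\,D(X^I,k)$.

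We have $T\simeq B\Gamma$. So the category of local systems on $T$ under convolution is $\mathrm{Mod}(k[\Gamma])$ with its usual tensor product. The $T$-action therefore makes $\mathcal C$ a $k[\Gamma]$-linear category, with $\Gamma$ acting by monodromy. Limits and colimits of presentable categories over a space agree, so
$$\mathcal C^{hT}\simeq\mathcal C\otimes_{\mathrm{Mod}(k[\Gamma])}\mathrm{Mod}(k).$$
The forgetful functor is right adjoint to base change.

By Lemma 2.3, the objects of $\mathcal A^I$ are compact generators of $\mathcal C$. Their mapping complexes lie in degree $0$, so their $k[\Gamma]$-linear structure involves no higher data. By Morita theory [Lu, §§4.8, 7.1.2], $\mathcal C\simeq\mathrm{Mod}(\mathcal A^I)$ as a $k[\Gamma]$-linear category, and $\mathcal C^{hT}\simeq\mathrm{Mod}(\mathcal K^I)$.

The adjunction $(\pi_{I*},\pi_I^!)$ is $T$-equivariant, and on generators $\pi_{I*}$ is the quotient functor $\mathcal A\to\mathcal A^I$. So $\pi_{I*}$ becomes induction, and its right adjoint becomes restriction. ∎

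Now assume that $z$ or $f$ is invertible in $k$. Restriction along an isogeny of tori whose degree is invertible in $k$ preserves Bott–Samelson complexes. By the Leray spectral sequence it is a quasi-isomorphism on $R\mathrm{Hom}$. So we may change $T$ by such isogenies, compatibly with the action on $X$.

Write $T$ as the product of a torus acting trivially and a maximal torus of $G/Z(G)^\circ$. By hypothesis, we may replace the latter by the adjoint or the simply connected torus. Outside type $A$ these two differ by an isogeny of invertible degree. We may therefore assume that the basis $(\lambda_i)$ consists of:

- elements acting trivially;
- a basis of the coweight lattice, for each factor not of type $A$;
- either $\epsilon_1,\dots,\epsilon_{n-1}$ or $\epsilon_1-\epsilon_2,\dots,\epsilon_{n-1}-\epsilon_n$, for each factor of type $A_{n-1}$.

In each case, the tuples $(e^{\lambda_i}-1)_i$ and $(\sigma(\lambda_i))_i$ differ by a matrix in $GL_r(\hat R)$. For a factor not of type $A$, both tuples generate its augmentation ideal and agree modulo its square. In type $A$, use $e^{\epsilon_i}-1=\sigma(\epsilon_i)$ and
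$$e^{\epsilon_i-\epsilon_{i+1}}-1=e^{-\epsilon_{i+1}}\sigma(\epsilon_i-\epsilon_{i+1}).$$

After changing the generators $\xi_i$ by this matrix, we have $d\xi_i=\sigma(\lambda_i)$. Give each $\xi_i$ weight $1$. Then **all the $\mathcal K^I$ carry compatible weight gradings**, preserved by the differential.

A *graded object* on $X^I$ is a weight-graded $\mathcal K^I$-module whose underlying module lies in $D_T(X^I,k)$. The functors $\pi_{I*}$ and $\pi_I^!$ act on graded objects. Write $N(j)$ for a shift of weights.

**Lemma 4.2.** *For graded objects $M,N$, we have $\bigoplus_jR\mathrm{Hom}_{\rm gr}(M,N(j))\simeq R\mathrm{Hom}(M,N)$.*

*Proof.* By adjunction, the right side is $R\mathrm{Hom}_{\rm gr}(M,\bigoplus_jN(j))$. Graded $R\mathrm{Hom}$ is a natural direct summand of ungraded $R\mathrm{Hom}$. So it suffices to show that $R\mathrm{Hom}_{\mathcal C^{hT}}(M,-)$ commutes with direct sums of copies of $N$. This holds in $\mathcal C$, where $M$ is compact. It remains true after taking $R\Gamma(BT,-)$, because $R\mathrm{Hom}_{\mathcal C}(M,N)$ is bounded and $BT$ has finitely many cells in each dimension. ∎

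## 5. Purity and the proof of Theorem A

For graded objects $M,N$, the module $H(M,N)=\bigoplus_i\mathrm{Hom}(M,N[i])$ is bigraded by Lemma 4.2. An element of degree $i$ that raises weights by $j$ is said to have **defect** $i+2j$. Defects add under composition. We will show that all morphisms between Bott–Samelson complexes have defect $0$.

Let $H_T=H^\bullet(BT,k)$ and $L=\mathrm{Frac}\,H_T$. Put $H_L(M,N)=H(M,N)\otimes_{H_T}L$. We use two standard facts.

**(P)** For Bott–Samelson complexes, $H(M,N)$ is free over $H_T$, and $H(M,N)\otimes_{H_T}k$ is the non-equivariant Ext module. This holds because their stalks and costalks are free and even [JMW].

**(L)** For distinct cells $c,c'$ of $X^I$, we have $H_L(\nabla_c,\nabla_{c'})=0$. Indeed, the $T$-fixed points are isolated. By the localization theorem, stalks and costalks at a fixed point agree after tensoring with $L$. The costalk of $\nabla_c$ at the fixed point of $c'$ is zero.

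**Step 1. Graded costandard objects.** The $\mathcal K$-module $\nabla_x$ has cohomology only in degree $0$. Since $\mathcal K$ lies in nonpositive degrees, $\nabla_x$ is determined by the $\mathcal A$-module $\mathrm{Hom}(-,\nabla_x)$. By Lemma 2.1, this is the quotient of $\mathcal A(-,\mathcal T_{\underline x})$ by the maps factoring through the $\mathcal T_{\underline y}$ with $y<x$, where $\underline x,\underline y$ are reduced words. That submodule is homogeneous. So $\nabla_x$ is a graded object.

Monodromy acts trivially on $\delta=\nabla_e$. Hence $\mathcal K(-,\delta)=\mathcal A(-,\delta)\otimes\bigwedge(\xi)$ has zero differential, and the module $\delta$ is $k\otimes^L_{\bigwedge(\xi)}\mathcal K(-,\delta)$. Therefore
$$H(\delta,\delta)=\mathrm{Ext}_{\bigwedge(\xi)}(k,k).$$
Its part of degree $2j$ has weight $-j$. So $H(\delta,\delta)$ has defect $0$.

**Step 2. Normalization.** Let $x,y$ lie in the same coset of a finite $W_I$. By (3) there is an isomorphism
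$$\theta_{x,y}:\pi_{I*}\nabla_x\to\pi_{I*}\nabla_y[\ell(x)-\ell(y)].$$
It generates a free $k$-module of rank one, so it is homogeneous. Call its defect $b(x,y)$.

This number does not depend on $I$. Indeed, there is a least $I$ with $x^{-1}y\in W_I$, and we can induce $\theta_{x,y}$ from there to any larger subset. Also, $b(x,y)+b(y,y')=b(x,y')$ within one coset. Each defining relation of $W$ lies in a finite parabolic subgroup. Hence there is a function $\beta:W\to\mathbb Z$ with
$$\beta(e)=0,\qquad b(x,y)=\beta(x)-\beta(y).$$

The bigraded map $H(\nabla_x,\nabla_x)\to H(\pi_{I*}\nabla_x,\pi_{I*}\nabla_x)$ is an isomorphism, since both sides equal $H_T$. Starting from Step 1 and conjugating by the $\theta_{x,xs}$, we find that all these algebras have defect $0$. Therefore each $H_L(\pi_{I*}\nabla_x,M)$ is graded by defect.

**Step 3. Pure objects.** Call a graded object $M$ on $X^I$ *pure* if $H_L(\pi_{I*}\nabla_x,M)$ lies in defect $\beta(x)$ for every $x\in W$. By (L) and Step 1, $\delta$ is pure. By adjunction, $\pi_I^!$ preserves purity.

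The functor $\pi_{I*}$ also preserves purity. To see this, consider
$$\bigoplus_{y\in xW_I}H_L(\nabla_y,M)\to H_L(\pi_{I*}\nabla_x,\pi_{I*}M),\qquad (\varphi_y)\mapsto\sum_y\pi_{I*}(\varphi_y)\circ\theta_{x,y}.$$
By (L), this is an isomorphism when $M$ is costandard. It is therefore an isomorphism for all $M\in D_T(X,k)$. It sends defect $\beta(y)$ to defect $\beta(y)+b(x,y)=\beta(x)$.

So every Bott–Samelson complex is a pure graded object.

**Step 4. Morphisms have defect zero.** For $M,N\in D_T(X^I,k)$, composition gives a map
$$H_L(M,N)\to\bigoplus_{x\in W/W_I}\mathrm{Hom}_L\big(H_L(\pi_{I*}\nabla_x,M),\,H_L(\pi_{I*}\nabla_x,N)\big).$$
By (L), it is an isomorphism for costandard objects, hence always.

Let $M,N$ be Bott–Samelson complexes. By purity, an element of $H(M,N)$ of nonzero defect maps to zero. It is therefore $H_T$-torsion, and it vanishes by (P).

**Step 5. Formality.** By Lemma 4.2, the dg category of Bott–Samelson complexes has a weight-graded model $\mathcal B=\bigoplus_j\mathcal B_j$. By Step 4, $\mathcal B_j$ has cohomology only in degree $-2j$. Deligne's truncation argument now gives quasi-isomorphisms of dg categories
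$$\mathcal B\ \longleftarrow\ \bigoplus_j\tau_{\le-2j}\mathcal B_j\ \longrightarrow\ H^\bullet(\mathcal B).$$
So $D_T(X^I,k)$ is formal.

For $D(X^I,k)$, take $T$ adjoint and restrict the graded objects to $\mathcal A^I$. By (P), the equivariant Ext modules surject onto the non-equivariant ones. These therefore have defect $0$, and the same truncation applies.

Finally, a general ring $k'$ as in Theorem A is an algebra over a subring $k\subset\mathbb Q$ satisfying the same hypotheses. The dg category over $k'$ is obtained from the one over $k$ by derived extension of scalars. Its cohomology over $k$ is free, so formality is preserved. Theorem A is proved. ∎

## 6. Proof of Theorem C

Choose a root datum in which the simple roots and the simple coroots are both linearly independent and primitive. We work on the dual group $\check{\mathcal G}$, whose torus $\check T$ has representation ring $R$.

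**The geometry.** Let $J=I\setminus\{1\}$, and put
$$F=\check P_I/\check P_J\cong\mathbb P^{n-1},\qquad Y=\check P_I\times^{\check P_J}\check P_{J\cup\{0\}}/\check P_J.$$
Then $Y$ is a $\mathbb P^1$-bundle over $F$ with a canonical section, which we also call $F$. The multiplication map $Y\to\check{\mathcal G}/\check P_I$ contracts $F$ to the base point. Since $W_I\cap s_0W_Is_0=W_J$, it maps $Y\setminus F$ isomorphically onto the orbit $\check P_Is_0\check P_I/\check P_I$. The normal bundle of $F$ is associated with the root of $\check{\mathcal G}$ at the node $0$, so it is $\mathcal O(-p)$.

Pull back along $\check X\to\check{\mathcal G}/\check P_I$. We obtain a resolution $g:Z\to\check X_{\le w}$ of the Schubert variety of $w$. It is an isomorphism away from $Z'=\check P_I/\check B$. Its exceptional divisor is $\iota:F\times Z'\hookrightarrow Z$.

**The parity sheaf.** The complex $g_*k_Z$ is parity, since $Z$ is smooth and the fibres are points or $F$. Let $i$ be the inclusion of $Z'$. The map $i^!g_*k_Z\to i^*g_*k_Z$ is multiplication by the Euler class of $\mathcal O(-p)$, which vanishes over $k$. So $g_*k_Z$ has no summand supported on $Z'$, and it is a shift of $\check{\mathcal E}_w$. Hence
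$$\check h_{e,w}=\dim H^\bullet(F,k)=n.$$

**The tilting sheaf.** Let $\underline w$ be $(s_{n-1},\dots,s_1,s_0)$ followed by a reduced word for the longest element of $W_I$. By the projective bundle formula, $\mathsf B_{\underline w}$ is the $\check T$-equivariant $K$-group of the Bott–Samelson variety of $\underline w$. Here $R$ acts on the left through the coefficients, and on the right through line bundles on $\check X$.

That variety maps birationally to $Z$ over $\check X$. Pullback followed by pushforward is the identity, so $\mathsf B=K_{\check T}(Z)$ is a direct summand of the bimodule $\mathsf B_{\underline w}$. Likewise $\mathsf B'=K_{\check T}(Z')$ is a summand of a Bott–Samelson bimodule. By §2.2, they determine tilting sheaves $\mathcal T$ and $\mathcal T'$ on $X$.

Since $\mathbb V\hat\Delta_x=R_x$, the multiplicity of $\Delta_x$ is the generic rank of the bimodule along the graph of $x$. By localization in $K$-theory, this is the number of $\check T$-fixed points over $x$. Thus
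$$(\mathcal T:\Delta_w)=1,\quad(\mathcal T:\Delta_e)=n,\quad(\mathcal T':\Delta_w)=0,\quad(\mathcal T':\Delta_e)=1.$$

Linearize $\mathcal O(1)$ on $F$, and let $\mathrm{pr}:F\times Z'\to Z'$ be the projection. For $0\le i,j<n$, define bimodule maps
$$a_i:\mathsf B'\to \mathsf B,\quad y\mapsto\iota_*(\mathcal O(i)\boxtimes y),\qquad\quad b_j:\mathsf B\to \mathsf B',\quad y\mapsto\mathrm{pr}_*(\mathcal O(j)\otimes\iota^*y).$$
By the self-intersection formula, $b_ja_i$ is left multiplication by an element of $R$ whose augmentation is
$$m_{ij}=\chi\big(F,\ \mathcal O(i+j)\cdot(1-\mathcal O(p))\big).$$

We have $K(F)\otimes k=k[t]/(t^n)$ with $t=1-\mathcal O(1)$. The pairing $(a,b)\mapsto\chi(ab)$ on this ring is perfect, and $1-\mathcal O(p)=t^p$. So the matrix $(m_{ij})$ has rank $n-p$ over $k$.

Monodromy on $\mathcal T'$ is unipotent, so $b_ja_i$ acts on $\mathcal T'$ as $m_{ij}$ plus a central nilpotent endomorphism. An invertible minor of size $n-p$ therefore splits $(\mathcal T')^{\oplus(n-p)}$ off $\mathcal T$. The complement contains $\mathcal T_w$ as a summand, and $\Delta_e$ occurs in it with multiplicity $p$. ∎

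## 7. Proof of Theorem B(1)

From now on $k$ is a field of characteristic $p$.

### 7.1. Mixed categories

Let $D^{\rm mix}$ and $D_T^{\rm mix}$ be the bounded homotopy categories of parity complexes on $X$, non-equivariant and equivariant respectively. Write $\{1\}$ for the shift of parity complexes, $[1]$ for the shift of chain complexes, and $\langle1\rangle=\{-1\}[1]$. Put $\mathrm{HOM}(M,N)=\bigoplus_j\mathrm{Hom}(M,N\langle j\rangle)$. The following results hold for all $p$.

**(M1)** [AR2, §§2–4; ARV]. Both categories have standard and costandard objects, which generate a perverse t-structure. The forgetful functor is t-exact and preserves $\Delta_w$, $\nabla_w$ and $IC_w$. The heart of $D^{\rm mix}$ is a graded highest weight category, and its tilting objects $\mathcal T_w^{\rm mix}\langle j\rangle$ generate $D^{\rm mix}$.

In the finite case, Ringel duality sends $\mathcal T^{\rm mix}_{w_0}$ to the projective cover of $\delta$. It gives $(\mathcal T_w^{\rm mix}:\Delta_x)=[\nabla_{xw_0}:IC_{ww_0}]$, with multiplicities summed over all twists. The same formula holds for ordinary perverse sheaves [BBM, AR1].

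**(M2)** [AMRW2, Theorem 1.2]. There is an equivalence between $D^{\rm mix}$ and the mixed category of $\check X$. It exchanges $\langle1\rangle$ and $\{1\}$, preserves standard and costandard objects, and sends $\mathcal T_w^{\rm mix}$ to $\check{\mathcal E}_w$. In particular, $\mathcal T_w^{\rm mix}$ satisfies (1).

For $p=2$, (M2) requires a root datum with primitive simple roots and coroots. Such a datum always exists, and $D^{\rm mix}$ does not depend on the choice.

Totalizing complexes of graded projective $\mathbf E$-modules gives a triangulated functor $\nu$ from either mixed category to the corresponding $\mathrm{per}(\mathbf E)$. (In the affine case $\mathbf E$ is a category with infinitely many objects.) It satisfies
$$\nu\langle1\rangle\cong\nu,\qquad\mathrm{HOM}(M,N)\cong\mathrm{Hom}(\nu M,\nu N).\tag{6}$$

**Lemma 7.1.** *Suppose that $D(X,k)$ or $D_T(X,k)$ is formal, so that $\nu$ takes values in it and fixes each $\mathcal E_w$. Then $\nu$ is t-exact and preserves $\Delta_w$, $\nabla_w$ and $IC_w$. Formula (1) holds if $D(X,k)$ is formal. In the finite case it also holds if $D_T(X,k)$ is formal.*

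*Proof.* In all these categories, $\Delta_w$ is characterized by a triangle $\Delta_w\to\mathcal E_w\to\mathcal F$. Here $\mathcal F$ lies in the triangulated subcategory generated by the twists of the $\mathcal E_x$ with $x<w$, and $\Delta_w$ is left orthogonal to that subcategory. By (6), $\nu$ preserves this characterization. Dually, it preserves $\nabla_w$.

Hence $\nu$ is t-exact. It preserves $IC_w$, the image of a nonzero map $\Delta_w\to\nabla_w$, and so it preserves composition multiplicities. In the finite case, (1) now follows from (M1) and (M2).

In the non-equivariant case, $\nu\mathcal T_w^{\rm mix}$ is tilting. It is indecomposable by (6), because a finite-dimensional graded algebra with local degree-zero part is local. So it is $\mathcal T_w$, and (M2) gives (1). ∎

### 7.2. Reduction to commutative algebra

The "if" parts of Theorem B follow from Theorem A. The variety $G/B$ is a Schubert variety in the affine flag variety, and a full dg subcategory of a formal dg category is formal. So for the "only if" parts we may assume that $X=G/B$, with $G$ almost simple of rank $r$.

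Let $\Lambda_{\rm ad}$ be the coweight lattice. Put
$$C=k[\Lambda_{\rm ad}]/\big(k[\Lambda_{\rm ad}]^W_+\big),\qquad H=H^\bullet(\check X,k),$$
where $+$ denotes the kernel of the augmentation. We use the main theorem of [BR1].

**(BR)** The sheaf $\mathcal T_{w_0}$ is the projective cover of $\delta$. Monodromy induces an isomorphism $C\cong\mathrm{End}(\mathcal T_{w_0})$. The functor $\mathrm{Hom}(\mathcal T_{w_0},-)$ to $C$-modules is fully faithful on tilting sheaves.

In particular $C$, like $H$, is a local algebra of dimension $|W|$.

Suppose that there is a $k$-linear triangulated equivalence $D(X,k)\cong\mathrm{per}(\mathbf E)$.

The left side is the perfect derived category of $\mathrm{End}(\bigoplus\mathcal T_w)$. By (BR), this is the endomorphism ring of a $C$-module having $C$ as a summand. So its centre is $C$.

By (6), the right side has the tilting generator $\nu(\bigoplus\mathcal T_w^{\rm mix})$. By (M2), its endomorphism ring is $\mathrm{Ext}^\bullet(\bigoplus\check{\mathcal E}_w,\bigoplus\check{\mathcal E}_w)$ with the grading forgotten. The centre of this ring contains $H$, since $\check{\mathcal E}_{w_0}$ is a shifted constant sheaf.

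Derived equivalent algebras have isomorphic centres [Rk]. Comparing dimensions gives $C\cong H$. Theorem B(1) therefore follows from the next proposition.

**Proposition 7.2.** *If $p$ is bad, the $k$-algebras $C$ and $H$ are not isomorphic.*

*Proof.* Write $\mathfrak m$ for maximal ideals. By [De], $H$ is generated by $H^2$ if and only if $p$ is not a torsion prime of the simply connected dual group. So for a torsion prime, $H$ has embedding dimension $\dim\mathfrak m/\mathfrak m^2>r$. The embedding dimension of $C$ is at most $r$.

The remaining bad primes are $p=2$ for $G$ of type $B_n$ with $n\ge2$, and $p=3$ for $G_2$. In both cases $H$ contains an element $u\in\mathfrak m\setminus\mathfrak m^2$ with $u^2=0$. Indeed, in standard coordinates the integral invariant quadratic form, which vanishes in $H$, reduces modulo $p$ to a square:
$$\textstyle\sum t_i^2=(\sum t_i)^2\quad(p=2),\qquad\quad t_1^2+t_1t_2+t_2^2=(t_1-t_2)^2\quad(p=3).$$
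We show that $C$ has no such element.

*Type $B_n$, $p=2$.* Here $C=k[[x_1,\dots,x_n]]/(e_1(y),\dots,e_n(y))$, where the $e_j$ are the elementary symmetric polynomials and
$$y_i=(1+x_i)+(1+x_i)^{-1}-2=x_i^2/(1+x_i).$$
Modulo $\mathfrak m^4$, the only relation is $\Phi=(\sum x_i)^2+\sum x_i^3$.

Suppose that $u$ has linear part $l\ne0$. Then $u^2\equiv l^2\pmod{\mathfrak m^4}$. If $u^2=0$ in $C$, then $l^2\equiv(a+l')\Phi \pmod{\mathfrak m^4}$, with $a\in k^\times$ and $l'$ linear. Comparing cubic terms shows that $(\sum x_i)^2$ divides $\sum x_i^3$. Now set $x_3=\dots=x_n=0$. This gives a contradiction, since $x_1+x_2$ does not divide $x_1^2+x_1x_2+x_2^2$.

*Type $G_2$, $p=3$.* Here $k[\Lambda_{\rm ad}]=k[z_1,z_2,z_3]/(z_1z_2z_3-1)$, and $W$ acts by permutations and simultaneous inversion. Put $a=\sum z_i-3$ and $b=\sum z_i^{-1}-3$. The $S_3$-invariants are $k[a,b]$, and inversion swaps $a$ and $b$. So $C$ is the quotient of the completed local ring at the identity by
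$$\Phi=a+b\in\mathfrak m^2\qquad\text{and}\qquad(a-b)^2=\prod(z_i-1)^2\in\mathfrak m^6.$$

Suppose that $u\in\mathfrak m\setminus\mathfrak m^2$ and $u^2=0$ in $C$. Then $\Phi$ is a unit times $u^2$ modulo $\mathfrak m^6$. So the Jacobian ideal of $\Phi$ lies in $(u)+\mathfrak m^5$, and has colength at least $5$. But in the coordinates $z_1,z_2$,
$$z_1\partial_1\Phi=(z_1-z_3)(1+z_2),\qquad z_2\partial_2\Phi=(z_2-z_3)(1+z_1).$$
The elements $1+z_i$ are units. So the Jacobian ring is $k[z_1]/(z_1^3-1)$, of dimension $3$. This is a contradiction. ∎

## 8. Proof of Theorem B(2)

We keep the notation of §7.2 and suppose that $D_T(G/B,k)$ is formal. A Bruhat-constructible perverse sheaf is $T$-equivariant if and only if $X_*(T)$ acts trivially on it by monodromy [BR1, §2.3]. Equivariant perverse sheaves form a full subcategory. We must rule out three cases.

### Case 1: type $B_n$ with $n\ge3$, and $p=2$

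Lemma 7.1 gives formula (1), which contradicts Theorem C.

### Case 2: $p$ is a torsion prime of the simply connected dual group

We use the mixed monodromy of [AMRW1], in the following form.

**Lemma 8.1.** *For $M\in D^{\rm mix}$ there is a linear map $\mu_M:X_*(T)\otimes k\to\mathrm{Hom}(M,M\langle2\rangle)$, natural in $M$, which factors through $\Lambda_{\rm ad}\otimes k$. If $M$ is perverse and $\mu_M=0$, then $M$ lifts to a perverse object of $D_T^{\rm mix}$. The forgetful functor is fully faithful on mixed perverse sheaves.*

*Proof.* Let $\mathfrak a=H_T^{>0}$. By (P), we can lift the terms of $M$ to equivariant parity complexes, and its differential $d$ to a map $\tilde d$. Then $\tilde d^2\equiv0\pmod{\mathfrak a}$.

Suppose that $\tilde d^2\equiv0\pmod{\mathfrak a^j}$ for some $j\ge1$. Its class modulo $\mathfrak a^{j+1}$ commutes with $d$, so it defines an element of
$$H_T^{2j}\otimes\mathrm{Hom}(M,M\langle2j\rangle[2-2j]).\tag{7}$$
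If this element is zero, subtracting a null-homotopy from $\tilde d$ makes $\tilde d^2\equiv0\pmod{\mathfrak a^{j+1}}$.

Define $\mu_M$ to be the element for $j=1$. If $\tilde\varphi$ lifts a chain map, then $h=\tilde d\tilde\varphi-\tilde\varphi\tilde d$ vanishes modulo $\mathfrak a$, and
$$\tilde d^2\tilde\varphi-\tilde\varphi\tilde d^2=\tilde dh+h\tilde d.$$
So $\mu$ is well defined and natural. We may choose $\tilde d$ equivariant for the adjoint torus, which gives the factorization.

If $M$ is perverse, (7) vanishes for $j\ge2$. For degree reasons the correction process stops. So $M$ lifts if $\mu_M=0$, and the lift is perverse by (M1).

Finally, filter an equivariant Hom complex by powers of $\mathfrak a$. The $j$-th graded piece has $i$-th cohomology $H_T^{2j}\otimes\mathrm{Hom}(M,N\langle2j\rangle[i-2j])$. For $M,N$ perverse, this vanishes when $j\ge1$ and $i\le1$. Full faithfulness follows. ∎

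Let $\mathcal P$ be the projective cover of $\delta$ in the heart of $D^{\rm mix}$. By (M1) and (M2), $\mathrm{HOM}(\mathcal P,\mathcal P)=H$. Let $U\subset H^2$ be the image of $\mu_{\mathcal P}$, and put
$$\rho=\dim_k\big((\Lambda_{\rm ad}/X_*(T))\otimes k\big).$$
Then $\dim U\le r-\rho$.

Let $M$ be the quotient of $\mathcal P$ by the images of the maps $\mathcal P\langle-2\rangle\to\mathcal P$ in $U$. Since $\mathcal P$ is projective and $H$ is commutative, $\mathrm{HOM}(M,M)=H/(U)$. Since $H$ needs a generator of degree greater than $2$, this algebra has embedding dimension at least $\rho+1$.

By naturality $\mu_M=0$, so $M$ has an equivariant lift $\tilde M$. Put $N=\nu\tilde M$. By (6) and Lemmas 7.1 and 8.1, $N$ is an equivariant perverse sheaf with simple head $\delta$, and $\mathrm{End}(N)=H/(U)$.

On the other hand, $N$ is a quotient of the projective object $\mathcal T_{w_0}$. Every endomorphism of $N$ lifts to $\mathcal T_{w_0}$, so by (BR) it is given by monodromy. Thus $\mathrm{End}(N)$ is a local quotient of $k[\Lambda_{\rm ad}/X_*(T)]$. It has embedding dimension at most $\rho$, a contradiction.

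### Case 3: $p$ is good and divides $\gcd(z,f)$

Then $G=SL_n/\mu_f$ with $n=zf$. Let $T_{\rm sc}$ and $T_{\rm ad}$ be the maximal tori of $SL_n$ and $PGL_n$. Consider
$$X^*(T_{\rm ad})\otimes k\to X^*(T)\otimes k\to X^*(T_{\rm sc})\otimes k.$$
Since $p\mid z$, both the first map and the composite have one-dimensional kernel. The kernels therefore coincide. It follows that $H_T\cong H_{T_{\rm sc}}$ as graded $H_{T_{\rm ad}}$-algebras.

By (P), the Ext-algebras for $T$ and $T_{\rm sc}$ are obtained by base change from the one for $T_{\rm ad}$. So they are isomorphic, compatibly with the idempotents.

The category $D_{T_{\rm sc}}(X,k)$ is formal by Theorem A. We therefore get an equivalence $D_T(X,k)\cong D_{T_{\rm sc}}(X,k)$ preserving each $\mathcal E_w$. As in Lemma 7.1, it is t-exact. It thus matches the projective covers of $\delta$ in the two categories of equivariant perverse sheaves.

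For $T$, this cover is the largest quotient of $\mathcal T_{w_0}$ on which $X_*(T)$ acts trivially. The group $\Lambda_{\rm ad}/X_*(T)$ is cyclic of order $z$. By (BR), the endomorphism ring of the cover is the local ring
$$C/(e^\lambda-1:\lambda\in X_*(T))=k[y]\big/\big(y^z-1,\ \tbinom ni(y^i-1):0<i<n\big).$$
If $\binom ni\ne0$ in $k$, then the $p$-part of $n$ divides $i$. So the dimension of this ring is the $p$-part of $z$. For $T_{\rm sc}$, the same computation gives the $p$-part of $n$. These differ because $p\mid f$, a contradiction.

The three cases cover every bad prime other than those excluded, and every good prime dividing $\gcd(z,f)$. Theorem B is proved. ∎

## References

- [Abe] N. Abe, *A bimodule description of the Hecke category*, Compos. Math. 157 (2021).
- [AMRW1] P. Achar, S. Makisumi, S. Riche, G. Williamson, *Free-monodromic mixed tilting sheaves on flag varieties*, arXiv:1703.05843.
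- [AMRW2] P. Achar, S. Makisumi, S. Riche, G. Williamson, *Koszul duality for Kac–Moody groups and characters of tilting modules*, J. Amer. Math. Soc. 32 (2019).
- [AR1] P. Achar, S. Riche, *Modular perverse sheaves on flag varieties I: tilting and parity sheaves*, Ann. Sci. Éc. Norm. Supér. 49 (2016).
- [AR2] P. Achar, S. Riche, *Modular perverse sheaves on flag varieties II: Koszul duality and formality*, Duke Math. J. 165 (2016).
- [ARV] P. Achar, S. Riche, C. Vay, *Mixed perverse sheaves on flag varieties of Coxeter groups*, arXiv:1802.07651.
- [AST] H. H. Andersen, C. Stroppel, D. Tubbenhauer, *Cellular structures using $U_q$-tilting modules*, Pacific J. Math. 292 (2018).
- [BBM] A. Beilinson, R. Bezrukavnikov, I. Mirković, *Tilting exercises*, Mosc. Math. J. 4 (2004).
- [BR1] R. Bezrukavnikov, S. Riche, *A topological approach to Soergel theory*, arXiv:1807.07614.
- [BR2] R. Bezrukavnikov, S. Riche, *Modular affine Hecke category and regular centralizer*, arXiv:2206.03738.
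- [De] M. Demazure, *Invariants symétriques entiers des groupes de Weyl et torsion*, Invent. Math. 21 (1973).
- [EE] J. N. Eberhardt, A. Eteve, *Universal Koszul duality for Kac–Moody groups*, arXiv:2408.14716.
- [JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014).
- [Lu] J. Lurie, *Higher Algebra*, 2017.
- [Ri] S. Riche, *Mixed modular perverse sheaves on affine flag varieties and Koszul duality*, arXiv:2411.01869.
- [Rk] J. Rickard, *Morita theory for derived categories*, J. London Math. Soc. 39 (1989).
- [RSW] S. Riche, W. Soergel, G. Williamson, *Modular Koszul duality*, arXiv:1209.3760.
- [Sch] O. Schnürer, *Equivariant sheaves on flag varieties*, arXiv:0809.4785.
- [Ta] J. Taylor, *Universal monodromic tilting sheaves*, arXiv:2305.03033.
- [Te] C. Teleman, *Gauge theory and mirror symmetry*, Proc. ICM 2014.
- [We] J. Weidner, *Modular equivariant formality*, arXiv:1312.4776.
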